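# A Yamada–Watanabe comparison theorem for stochastic Volterra equations, including the critical Hölder exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove comparison, pathwise uniqueness and strong existence for scalar stochastic Volterra equations with an arbitrary square-integrable completely positive kernel. The modulus of continuity of the diffusion coefficient need only satisfy an integral test, which for the constant kernel is the Yamada–Watanabe condition. For the kernel $t^{\alpha-1}$ the test covers the critical Hölder exponent $1/(2\alpha)$, the remaining open case on the Hölder scale. We also show that our conditions on the kernel and on the input curves are necessary.

## 1. Introduction

We study, on a finite interval $[0,T]$, the equation
$$
X_t=g(t)+\int_0^tK(t-s)b(s,X_s)\,ds+\int_0^tK(t-s)\sigma(s,X_s)\,dB_s. \tag{1}
$$
A comparison principle says that any two solutions with ordered data and the same Brownian motion are ordered. It implies pathwise uniqueness.

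### 1.1 Previous results

**Comparison.** Cañadas and Friesen [CF, Theorem 2.5], extending Alfonsi [Al], proved comparison for *Lipschitz* $b$ and $\sigma$. Their kernel is completely monotone, or else continuous, nonincreasing and nonnegativity preserving. They also need a Hölder-type condition on $K$ and extra integrability of $g$. For non-Lipschitz coefficients they obtain only the existence of one ordered pair of weak solutions [CF, Theorem 2.11].

**Uniqueness.** For sufficiently smooth kernels, pathwise uniqueness holds for $\frac12$-Hölder $\sigma$ [AE, PS1, AS], as in the classical case [YW]. For the fractional kernel $K(t)=t^{\alpha-1}/\Gamma(\alpha)$ with $\frac12<\alpha<1$, Mytnik and Salisbury [MS] proved it for $\gamma$-Hölder $\sigma$ with $\gamma>1/(2\alpha)$. Prömel and Scheffels [PS2] added state-dependent drifts.

**Nonuniqueness.** Neuman [N] and Huber [H1] disproved pathwise uniqueness for the rough square-root equation. Xiong and Zheng [XZ, Theorem 1.1] treated the fractional kernel for every $0<\gamma<1/(2\alpha)$. Their result gives, for example, two distinct continuous nonnegative solutions on $[0,\infty)$ with the same Brownian motion when $g=1$, $b=0$ and $\sigma(x)=(x^+)^\gamma$. Huber [H2] independently treated $\frac12\le\gamma<1/(2\alpha)$. He conjectured that pathwise uniqueness holds at $\gamma=1/(2\alpha)$.

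### 1.2 Setting

The filtration satisfies the usual conditions, and $B$ is a Brownian motion for it. Throughout, $g,K\in L^2(0,T)$ and $K\ne0$. All drift and diffusion coefficients are measurable and bounded in absolute value by $c_0(t)+C_0|x|$, with $c_0\in L^2(0,T)$.

A *solution* is a predictable process with square-integrable paths that satisfies (1) $dt\otimes\mathbb P$-a.e. Inequalities between processes are also meant $dt\otimes\mathbb P$-a.e. For processes continuous on $(0,T]$, they then hold almost surely for all $t\in(0,T]$.

Write $*$ for convolution on $[0,T]$ and $\|\cdot\|_p$ for the norm of $L^p(0,T)$. For $\lambda\ge0$, define $K_\lambda\in L^2(0,T)$ and the operator $P_\lambda$ by
$$
K_\lambda+\lambda K*K_\lambda=K,\qquad P_\lambda\phi=\lambda K_\lambda*\phi .
$$
Following Clément and Nohel [CN], $K$ is *completely positive* if
$$
K_\lambda\ge0\quad\text{and}\quad\lambda\|K_\lambda\|_1\le1\qquad\text{for all }\lambda>0 .
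$$
Completely monotone kernels have this property [GLS, Chapter 5]. We order input curves by the cone
$$
\mathcal C_K=\{g\in L^2(0,T):P_\lambda g\le g\text{ for all }\lambda>0\}.
$$
For completely positive $K$, this cone contains every nonnegative nondecreasing function in $L^2(0,T)$. It also contains $K*\pi$ for every finite positive measure $\pi$.

A *modulus* is a continuous nondecreasing function $\rho$ on $[0,\infty)$, vanishing exactly at $0$, such that $\rho(\varepsilon)/\varepsilon$ is nonincreasing. For completely positive $K$ put
$$
\Lambda_K(x)=\min\{\lambda\ge1:\ x\|K_\lambda\|_2\le1\}.
$$
This is well defined by Lemma 5(a), and it is nondecreasing in $x$. Our hypothesis is the following.

**(H)** $K$ is completely positive, and $|\sigma(t,x)-\sigma(t,y)|\le\rho(|x-y|)$ for a modulus $\rho$ satisfying
$$
\int_0^1\frac{d\varepsilon}{\varepsilon^2\,\Lambda_K\big(4\rho(\varepsilon)/\varepsilon\big)}=\infty. \tag{2}
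$$

For $K=1$ we have $\Lambda_K(x)\sim x^2/2$. Then (2) is exactly the Yamada–Watanabe condition $\int_0^1\rho(\varepsilon)^{-2}d\varepsilon=\infty$.

### 1.3 Results

**Theorem 1 (comparison).** *Assume (H). Let $X^1,X^2$ be any solutions of (1) with data $(g_1,b_1,\sigma)$ and $(g_2,b_2,\sigma)$, driven by the same Brownian motion. Suppose that $g_2-g_1\in\mathcal C_K$ and that, for some $L\ge0$,*
$$
b_1(t,x)-b_2(t,y)\le L(x-y)\qquad\text{whenever }x\ge y. \tag{3}
$$
*Then $X^1\le X^2$.*

Condition (3) holds if $b_1\le b_2$ and one of the two drifts is one-sided Lipschitz. The drifts need not be continuous.

**Theorem 2 (strong solutions).** *Assume (H), and let $b$ be continuous in $x$. Then (1) has a smallest and a largest solution. Both are adapted to the augmented filtration of $B$. Both are nondecreasing in $b$, and in $g$ for the order given by $\mathcal C_K$. They coincide if $b$ is one-sided Lipschitz.*

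**Corollary 3.** *Let $K$ be completely positive, let $\rho$ be a modulus, and put $\ell(t)=\log(e+1/t)$. Condition (2) holds in each of the following cases.*

*(a) $\rho(\varepsilon)=C\varepsilon$.*

*(b) $K$ is bounded and $\int_0^1\rho(\varepsilon)^{-2}d\varepsilon=\infty$.*

*(c) $K(t)\le Ct^{\alpha-1}\ell(t)^\kappa$, and $\rho(\varepsilon)\le C\varepsilon^{1/(2\alpha)}\ell(\varepsilon)^\beta$ for $\varepsilon\le1$, where $\frac12<\alpha\le1$, $\kappa,\beta\ge0$ and*
$$
\kappa+2\alpha\beta\le2\alpha-1 .
$$

Case (c) with $\kappa=\beta=0$ proves Huber's conjecture. Together with [XZ], it settles the Hölder scale:

> For the fractional kernel, Lipschitz drifts and $\gamma\in(0,1]$, comparison and pathwise uniqueness hold for all $\gamma$-Hölder $\sigma$ and all horizons if and only if $\gamma\ge1/(2\alpha)$.

Case (b) needs no smoothness of $K$. Case (c) with $\alpha=\kappa=1$ and $\beta=0$ shows that the Volterra square-root equation is strongly well posed for the unbounded completely monotone kernel $\log(1+1/t)$.

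**Theorem 4 (necessity).** *For any nonzero $K\in L^2(0,T)$ the following are equivalent.*

*(i) $K$ or $-K$ is completely positive.*

*(ii) For all Lipschitz $b,\sigma$, the solution with $g\equiv x$ is nondecreasing in $x$.*

*(iii) The solution of $Y_t=1+\int_0^tK(t-s)Y_s\,dB_s$ is nonnegative.*

*Moreover, if inputs $g_1,g_2$ give $X^1\le X^2$ for $\sigma=0$ and every drift $b(x)=-\lambda x$, $\lambda>0$, then $g_2-g_1\in\mathcal C_K$.*

The sign in (i) reflects the symmetry $(K,b,\sigma)\mapsto(-K,-b,-\sigma)$. Comparison between the drifts $0$ and $1$ selects the positive sign. For $C^1$ kernels, [CF, Theorem 3.2] characterised (iii) through a family of control problems. Theorem 4 identifies the kernels themselves.

Theorem 1 contains [CF, Theorem 2.5]. Indeed, the kernels there are nonnegative and satisfy (iii), so they are completely positive. The terms $K*h_i$ in their inputs can be absorbed into the drifts.

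We do not claim that (2) is sharp at the logarithmic level for singular kernels. For $\alpha<1$ and $\gamma=1/(2\alpha)$, Huber [H2, Corollary 10.7] obtains nonuniqueness for certain kernels $K\asymp t^{\alpha-1}\ell^\kappa$ with $\kappa>2\alpha$. We obtain uniqueness for $\kappa\le2\alpha-1$, and leave the intermediate range open.

### 1.4 Method

Above a level $\varepsilon$, the difference of two solutions obeys a linear equation with a large but bounded noise multiplier. That equation preserves positivity, so its $L^1$ bound does not depend on the multiplier. Li, Xiong and Yang [LXY] use a bound of this kind, within a short-time comparison scheme, to settle the critical exponent $3/4$ for the stochastic heat equation.

We control the remaining noise by adding damping, an idea familiar from generalized couplings [KS, Ha]. Our damping acts only above the level $\varepsilon$. Lemma 8 shows that its $L^1$ cost is *quadratic* in the remaining noise. This allows a summation over scales, which yields (2).

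## 2. Preliminaries

Let $\mathcal H$ be the Hilbert space of predictable processes with inner product $\langle X,Y\rangle=\mathbb E\int_0^TX_tY_t\,dt$ and norm $\|\cdot\|$. For $k\in L^2(0,T)$ and $\theta\in\mathcal H$, put
$$
(k\diamond\theta)_t=\int_0^tk(t-s)\theta_s\,dB_s .
$$
This is defined for a.e. $t$. It has a version in $\mathcal H$, by approximation of $k$ with smooth kernels. Young's inequality, Itô's isometry and the stochastic Fubini theorem give
$$
\|k*\theta\|\le\|k\|_1\|\theta\|,\qquad\|k\diamond\theta\|\le\|k\|_2\|\theta\|,\qquad l*(k\diamond\theta)=(l*k)\diamond\theta .
$$
In the equivalent *weighted norm* $\|e^{-\nu t}\theta\|$, the same bounds hold with $e^{-\nu t}k$ in place of $k$. The constants then tend to $0$ as $\nu\to\infty$. This has three standard consequences.

* **(F1)** An equation with predictable coefficients, uniformly Lipschitz in $x$ and with values at $x=0$ in $\mathcal H$, has a unique solution in $\mathcal H$. It is given by Picard iteration and depends continuously on $g$.
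* **(F2)** Every solution of (1) lies in $\mathcal H$, with norm bounded in terms of $K,T,\|g\|_2,\|c_0\|_2,C_0$. To see this, estimate $X1_{[0,\tau]}$ for $\tau=\inf\{t:\int_0^tX_s^2ds\ge R\}$ and let $R\to\infty$.
* **(F3)** If $z,\omega,k\in L^1(0,T)$ and $0\le z\le\omega+k*z$, then $\|z\|_1\le C_k\|\omega\|_1$.

The operators $I+\lambda K*$ and $I-P_\lambda$ are mutually inverse, and
$$
K_\lambda-K_\mu=(\mu-\lambda)K_\mu*K_\lambda. \tag{4}
$$
Applying $I-P_\lambda$ to an identity $Z=g+K*D+K\diamond\theta$ gives
$$
Z=(g-P_\lambda g)+K_\lambda*(D+\lambda Z)+K_\lambda\diamond\theta. \tag{5}
$$

From here to the end of Section 5, $K$ is completely positive. In particular, $P_\lambda$ preserves positivity and is a contraction on $L^2(0,T)$, on $L^\infty(0,T)$ and on $\mathcal H$.

**Lemma 5.**

*(a) $0\le K_\mu\le K_\lambda\le K$ for $\lambda\le\mu$. The function $\lambda\mapsto\|K_\lambda\|_2$ is positive and continuous on $(0,\infty)$, and tends to $0$ at infinity.*

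*(b) As $\lambda\to\infty$, $\int_0^Te^{-t}\lambda K_\lambda(t)\,dt\to1$ and $P_\lambda\to I$ strongly.*

*(c) $\mathcal C_K$ is the $L^2$-closure of $\{K*\phi:0\le\phi\in L^2(0,T)\}$.*

*(d) For $\mu>0$, the kernel $K_\mu$ is completely positive, $\Lambda_{K_\mu}\le\Lambda_K$, and $(I-P_\mu)\mathcal C_K\subset\mathcal C_{K_\mu}$.*

*Proof.* (a) Monotonicity and continuity follow from (4). If $K_\lambda=0$, then $K=0$, which is excluded. The limit follows from $\|K_\lambda\|_1\le1/\lambda$ and dominated convergence.

(b) Since $K-K_\lambda=\lambda K_\lambda*K$,
$$
\int_0^Te^{-t}(K-K_\lambda)\,dt\le\int_0^Te^{-t}\lambda K_\lambda\,dt\int_0^Te^{-t}K\,dt .
$$
This proves the first limit. As $\lambda K_\lambda\ge0$ has mass at most $1$, it is therefore an approximate identity.

(c) The cone is closed. It contains $K*\phi$ for $\phi\ge0$, because $(I-P_\lambda)(K*\phi)=K_\lambda*\phi$. Conversely, any $g\in\mathcal C_K$ is the limit of $P_\lambda g=K*[\lambda(g-P_\lambda g)]$.

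(d) By (4), $(K_\mu)_\lambda=K_{\mu+\lambda}$. Now use (a) and (c). ∎

**Lemma 6.** *Put $J_\lambda(u)=\int_0^{T-u}K(v)K_\lambda(u+v)\,dv$. Then*
$$
\lambda\|J_\lambda\|_2\le\|K_\lambda\|_2, \tag{6}
$$
$$
\lambda\|K_\lambda\|_2^2\le3\mu\|K_\mu\|_2^2\qquad(0<\lambda\le\mu). \tag{7}
$$

*Proof.* For (6) we convolve on the whole line. Let $k$ be $K_\lambda$ extended by zero to $\mathbb R$, and let $0<c<\lambda$. Since $c\|k\|_1<1$, the series $H=\sum_{j\ge1}c^{j-1}k^{*j}$ converges in $L^2(\mathbb R)$, and $H-ck*H=k$.

Put $\check H(t)=H(-t)$. The Fourier transforms of $H$ and $\check H$ have the same modulus, so Plancherel's theorem gives
$$
\|\check H-ck*\check H\|_{L^2(\mathbb R)}=\|H-ck*H\|_{L^2(\mathbb R)}=\|K_\lambda\|_2 .
$$
At $u>0$, the function on the left equals $-c\int_0^\infty H(v)k(u+v)\,dv$. As $c\uparrow\lambda$, the function $H$ increases on $[0,T]$ to $(I-P_\lambda)^{-1}K_\lambda=K$. Monotone convergence proves (6).

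Next, $K=K_\mu+\mu K*K_\mu$ and (6) give
$$
\int_0^TKK_\mu=\|K_\mu\|_2^2+\mu\int_0^TJ_\mu K_\mu\le2\|K_\mu\|_2^2 .
$$
By (4), $\|K_\lambda-K_\mu\|_2^2\le(1-\lambda/\mu)^2\|K_\lambda\|_2^2\le(1-\lambda/\mu)\|K_\lambda\|_2^2$. Expanding the square and using $K_\lambda\le K$,
$$
\frac\lambda\mu\|K_\lambda\|_2^2\le2\int_0^TK_\lambda K_\mu-\|K_\mu\|_2^2\le3\|K_\mu\|_2^2 .\qquad∎
$$

## 3. Positivity for linear equations

**Lemma 7.** *Let $a$ be bounded and predictable, $g\in\mathcal C_K$ and $0\le F\in\mathcal H$. Then the solution $V\in\mathcal H$ of*
$$
V=g+K*F+K\diamond(aV)
$$
*is nonnegative, and $\mathbb EV=g+K*\mathbb EF$.*

*Proof.* The formula for the mean is immediate. By Lemma 5(c) and (F1), we may assume $g=0$. Fix $n>0$ with $|a|\le n$.

*Step 1: a deterministic statement.* Fix $\lambda>0$ and write $P=P_\lambda$. Let $Q$ be convolution with a kernel lying between $0$ and $\lambda K_\lambda$. Let $c$ be a measurable function with $|c|\le\lambda/4$. We claim that, for $v,\phi\in L^2(0,T)$,
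$$
v=K*(\phi+cQv),\quad\phi\ge0\qquad\Longrightarrow\qquad v\ge0. \tag{8}
$$
Applying $I-P$ gives $v-Pv=K_\lambda*\phi+P(\lambda^{-1}cQv)$. Put $w=(I-\frac12P)v$, so that $v=Rw$ with $R=\sum_{j\ge0}(P/2)^j$. Since $(I-\frac12P)^2=I-P+\frac14P^2$, we get
$$
w=K_\lambda*\phi+Aw,\qquad A=\tfrac12P+P\big(\tfrac14P+\lambda^{-1}cQ\big)R .
$$
The operator $A$ preserves positivity. It is dominated by $\frac12P+\frac12P^2R$, which is convolution with an integrable kernel. Hence $A$ is a strict contraction in a weighted norm. Its Neumann series gives $w\ge0$, and so $v=Rw\ge0$.

*Step 2: approximation by bounded noise.* Extend kernels and integrands by zero outside $[0,T]$. Let $\delta\to0$ with $T/\delta\in\mathbb N$. By Cauchy–Schwarz, $\int_0^{2\delta}K=o(\sqrt\delta)$. We can therefore choose $\lambda=\lambda(\delta)$ such that
$$
\lambda\sqrt\delta\to\infty,\qquad\lambda\int_0^{2\delta}K\to0. \tag{9}
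$$
Let $\xi_i$ be the increment $\Delta_i=B_{i\delta}-B_{(i-1)\delta}$ clipped to the interval $[-\lambda\delta/(4n),\lambda\delta/(4n)]$. For $\theta\in\mathcal H$ define $S_\delta\theta\in\mathcal H$ by
$$
(S_\delta\theta)_t=\sum_{1\le i<T/\delta}\frac{\xi_i}{\delta}\int_{i\delta}^{(i+1)\delta}K(t-s)\theta_{s-2\delta}\,ds .
$$
The $i$-th integral is $\mathcal F_{(i-1)\delta}$-measurable. The variable $\xi_i$ is centred, independent of $\mathcal F_{(i-1)\delta}$, and has variance at most $\delta$. The terms are thus orthogonal, and Cauchy–Schwarz gives
$$
\mathbb E(S_\delta\theta)_t^2\le\int_0^tK(t-s)^2\,\mathbb E\theta_{s-2\delta}^2\,ds. \tag{10}
$$

We claim that $S_\delta\theta\to K\diamond\theta$ in $\mathcal H$. Replacing $\xi_i$ by $\Delta_i$ causes a squared error of at most
$$
\delta^{-1}\mathbb E(\Delta_1-\xi_1)^2\,\|K\|_2^2\|\theta\|^2,
$$
which tends to $0$ by (9). After this replacement, both expressions are bilinear in $(K,\theta)$ and bounded by $\|K\|_2\|\theta\|$. By density we may replace $K$ by a function in $C_c^1(0,T)$, and take $\theta=\zeta1_{(u,v]}$ with $\zeta$ bounded and $\mathcal F_u$-measurable. The sum is then an Itô integral whose integrand converges boundedly, for a.e. $s$, to $K(t-s)\theta_s$. This proves the claim.

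Let $U_\delta$ be convolution with $\lambda K_\lambda(\cdot+2\delta)$. This kernel is nonnegative and has mass at most $1$. By Lemma 5(a),(b) and (9), it is an approximate identity. Hence the operators $\theta\mapsto S_\delta(aU_\delta\theta)$ converge strongly to $\theta\mapsto K\diamond(a\theta)$. By (10), they all have norm at most $\frac12$ in one weighted norm. It follows that the solutions of
$$
V^\delta=K*F+S_\delta(aU_\delta V^\delta)
$$
converge to $V$ in $\mathcal H$.

Almost every path of $V^\delta$ satisfies the equation in (8). Here $\phi=F$, the kernel of $Q$ is $\lambda K_\lambda1_{[2\delta,T]}$, and $c(s)=\delta^{-1}\xi_ia_{s-2\delta}$ on $(i\delta,(i+1)\delta]$, with $c=0$ on $[0,\delta]$. Thus $V^\delta\ge0$, and so $V\ge0$. ∎

## 4. The main estimate

### 4.1 The cost of damping

For $\varepsilon>0$ put
$$
\chi(w)=\max(-\varepsilon,\min(w,\varepsilon)),\qquad f(w)=w-\chi(w).
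$$
The function $f$ is nondecreasing and $1$-Lipschitz, and vanishes on $[-\varepsilon,\varepsilon]$. Also $\chi f=\varepsilon|f|$.

**Lemma 8.** *Let $n,\lambda>0$ satisfy $n\|K_\lambda\|_2\le\frac12$. Let $a$ be predictable with $|a|\le n$, and let $h\in\mathcal H$. Then the solution $W\in\mathcal H$ of*
$$
W=-\lambda K*f(W)+K\diamond(aW+h) \tag{11}
$$
*satisfies*
$$
\mathbb E\int_0^T|f(W_t)|\,dt\le\frac{3}{2\varepsilon n^2}\,\big\|\,\varepsilon|a|+|h|\,\big\|^2 .
$$

*Proof.* Put $\vartheta=aW+h$. By (5),
$$
W=Y+N,\qquad Y=P_\lambda\chi(W),\qquad N=K_\lambda\diamond\vartheta .
$$
Since $|Y|\le\varepsilon$, we have $f(Y)=0$. So $f(W)$ lies between $0$ and $N$. Define
$$
G=N-f(W)=\chi(W)-Y .
$$
Then $|f(W)|\le|N|$ and $|G|\le|N|$.

*Step 1: an $L^2$ bound.* Let $M=\|K_\lambda\|_2\|\vartheta\|$, so that $\|G\|\le\|N\|\le M$. We have $|\vartheta|\le n|N|+\varepsilon|a|+|h|$. Therefore $M\le\frac12M+\frac1{2n}\|\varepsilon|a|+|h|\|$, that is,
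$$
M\le n^{-1}\big\|\,\varepsilon|a|+|h|\,\big\|. \tag{12}
$$

*Step 2: an energy inequality.* Since $Y=P_\lambda(Y+G)$, we have $\|Y\|\le\|Y+G\|$. Equivalently, $-\langle Y,G\rangle\le\frac12\|G\|^2$. Hence
$$
\begin{aligned}
\varepsilon\,\mathbb E\int_0^T|f(W_t)|\,dt&=\langle\chi(W),f(W)\rangle=\langle Y+G,N-G\rangle\\
&\le\langle Y,N\rangle+\langle G,N\rangle-\tfrac12\|G\|^2\\
&\le\langle Y,N\rangle+\tfrac12M^2 .
\end{aligned}\tag{13}
$$

*Step 3: the cross term.* The identity $(I-P_\lambda)Y=P_\lambda G$ gives $Y=\lambda K*G$. Thus
$$
\langle Y,N\rangle=\lambda\int_0^T\!\!\int_s^TK(t-s)\,\mathbb E[G_sN_t]\,dt\,ds .
$$
Fix $s$ with $\mathbb EG_s^2<\infty$. Let $\int_0^s\psi_u\,dB_u$ be the orthogonal projection of $G_s$ onto the closed space of square-integrable Itô integrals over $[0,s]$. Then $\mathbb E\int_0^s\psi_u^2\,du\le\mathbb EG_s^2$. Since $G_s$ is $\mathcal F_s$-measurable, for a.e. $t>s$ we have
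$$
\mathbb E[G_sN_t]=\mathbb E\int_0^s\psi_uK_\lambda(t-u)\vartheta_u\,du .
$$
For $0\le u\le s$, positivity of the kernels gives $\int_s^TK(t-s)K_\lambda(t-u)\,dt\le J_\lambda(s-u)$. By Tonelli and Cauchy–Schwarz,
$$
\int_s^TK(t-s)\,|\mathbb E[G_sN_t]|\,dt\le(\mathbb EG_s^2)^{1/2}\Big(\int_0^sJ_\lambda(s-u)^2\,\mathbb E\vartheta_u^2\,du\Big)^{1/2}.
$$
Integrating in $s$ and using (6), we obtain
$$
\langle Y,N\rangle\le\lambda\|J_\lambda\|_2\,\|\vartheta\|\,\|G\|\le M^2 .
$$
Together with (12) and (13), this proves the lemma. ∎

### 4.2 Choosing the level

Write
$$
n(\varepsilon)=\frac{\rho(\varepsilon)}\varepsilon,\qquad\lambda(\varepsilon)=\Lambda_K(2n(\varepsilon)).
$$
For $z\ge0$ and $Z\in\mathcal H$ put
$$
w_\varepsilon(z)=\begin{cases}\rho(z)/\rho(\varepsilon),&z\le\varepsilon,\\ n(z)/n(\varepsilon),&z>\varepsilon,\end{cases}
\qquad m_Z(\varepsilon)=\big\|w_\varepsilon(|Z|)\big\|^2 .
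$$
Since $\rho$ is a modulus, $0\le w_\varepsilon\le1$. In particular $m_Z\le T$.

**Lemma 9.** *Assume (2). For every $\eta>0$ there is a finite set $E_\eta\subset(0,\eta]$ such that*
$$
\min_{\varepsilon\in E_\eta}\ \varepsilon\,\lambda(\varepsilon)\,m_Z(\varepsilon)\le\eta\qquad\text{for every }Z\in\mathcal H .
$$

*Proof.* If $n(\cdot)$ is bounded, then so is $\lambda(\cdot)$, and a single small $\varepsilon$ suffices. Assume therefore that $n(0+)=\infty$.

We use a discretisation of $\rho$ that is standard in interpolation theory [BK]. Put $\varepsilon_0=1$. Let $\varepsilon_{j+1}$ be the largest $\varepsilon>0$ such that
$$
\rho(\varepsilon)\le\tfrac12\rho(\varepsilon_j)\quad\text{and}\quad n(\varepsilon)\ge2n(\varepsilon_j).
$$
Then $\varepsilon_{j+1}\le\varepsilon_j/4$. By continuity, one of the two inequalities is an equality at $\varepsilon_{j+1}$.

Summing geometric series separately over $\varepsilon_j\ge z$ and over $\varepsilon_j<z$ gives $\sum_jw_{\varepsilon_j}(z)^2\le\frac43+\frac43$ for all $z\ge0$. Hence
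$$
\sum_jm_Z(\varepsilon_j)\le3T. \tag{14}
$$

Put $\lambda_j=\lambda(\varepsilon_j)$ and $p_j=1/(\varepsilon_j\lambda_j)$. We show that $\sum_jp_j=\infty$. Let $I_j$ be the part of the integral (2) over $[\varepsilon_{j+1},\varepsilon_j]$. Take $j$ so large that $\lambda_j>1$. By continuity and minimality, $2n(\varepsilon_j)\|K_{\lambda_j}\|_2=1$.

*Case 1: $n(\varepsilon_{j+1})=2n(\varepsilon_j)$.* On the interval we have $4n(\varepsilon)\ge2n(\varepsilon_{j+1})$. Hence $\Lambda_K(4n(\varepsilon))\ge\lambda_{j+1}$, and $I_j\le p_{j+1}$.

*Case 2: $\rho(\varepsilon_{j+1})=\frac12\rho(\varepsilon_j)$.* On the interval we have $4n(\varepsilon)\ge2n(\varepsilon_j)\,\varepsilon_j/\varepsilon$. So $\mu=\Lambda_K(4n(\varepsilon))$ satisfies
$$
\mu\ge\lambda_j,\qquad\|K_\mu\|_2\le\frac{\varepsilon}{\varepsilon_j}\|K_{\lambda_j}\|_2 .
$$
By (7), $\varepsilon^2\mu\ge\varepsilon_j^2\lambda_j/3$. Hence $I_j\le3p_j$.

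Thus (2) forces $\sum_jp_j=\infty$. Choose $j_0$ with $\varepsilon_{j_0}\le\eta$, and then $j_1$ with $\sum_{j=j_0}^{j_1}p_j>3T/\eta$. By (14), some $j\in[j_0,j_1]$ satisfies $m_Z(\varepsilon_j)\le\eta p_j$. Take $E_\eta=\{\varepsilon_{j_0},\dots,\varepsilon_{j_1}\}$. ∎

### 4.3 A substitute for Tanaka's formula

**Proposition 10.** *Assume (2). For every $\eta>0$ there is a constant $C_\eta$, depending only on $\eta,K,\rho,T$, with the following property. Let $g\in\mathcal C_K$, and let $Z,D,\theta,r\in\mathcal H$ satisfy*
$$
Z=-g+K*D+K\diamond(\theta+r),\qquad|\theta|\le\rho(|Z|).
$$
*Then there is a function $\omega\ge0$ such that*
$$
\mathbb EZ^+\le K*\mathbb ED^++\omega,\qquad\|\omega\|_1\le\eta+C_\eta\|r\|^2 .
$$
*In particular, if $r=0$, then $\mathbb EZ^+\le K*\mathbb ED^+$.*

*Proof.* Fix $\varepsilon>0$, and put $n=n(\varepsilon)$ and $\lambda=\lambda(\varepsilon)$. Then $\lambda\ge1$ and $n\|K_\lambda\|_2\le\frac12$. Write $\theta+r=aZ+h$, where
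$$
a=\frac\theta Z\,1_{\{|Z|>\varepsilon\}},\qquad h=\theta\,1_{\{|Z|\le\varepsilon\}}+r .
$$
Then $|a|\le n$ and
$$
\varepsilon|a|+|h|\le\rho(\varepsilon)\,w_\varepsilon(|Z|)+|r| .
$$
Let $W$ solve (11). Lemma 8 gives
$$
\mathbb E\int_0^T|f(W_t)|\,dt\le3\varepsilon\Big(m_Z(\varepsilon)+\frac{\|r\|^2}{\rho(\varepsilon)^2}\Big). \tag{15}
$$

The process $V=Z-W$ solves the linear equation
$$
V=-g+K*(D+\lambda f(W))+K\diamond(aV).
$$
Let $\overline V$ solve
$$
\overline V=K*(D^++\lambda|f(W)|)+K\diamond(a\overline V).
$$
Lemma 7 applies both to $\overline V$ and to $\overline V-V$. Hence $V^+\le\overline V$, and so $Z^+\le\overline V+\varepsilon+|f(W)|$. Taking expectations,
$$
\mathbb EZ^+\le K*\mathbb ED^++\omega,\qquad\omega=\varepsilon+\mathbb E|f(W)|+\lambda K*\mathbb E|f(W)| .
$$
By (15) and $\lambda\ge1$,
$$
\|\omega\|_1\le\varepsilon T+3(1+\|K\|_1)\,\varepsilon\lambda(\varepsilon)\Big(m_Z(\varepsilon)+\frac{\|r\|^2}{\rho(\varepsilon)^2}\Big).
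$$
Choose $\varepsilon\in E_{\eta'}$ by Lemma 9, with $\eta'=\eta/(T+3+3\|K\|_1)$. The terms not involving $r$ sum to at most $\eta$. The coefficient of $\|r\|^2$ is bounded by its maximum over the finite set $E_{\eta'}$. For $r=0$, let $\eta\to0$. ∎

## 5. Comparison and existence

### Proof of Theorem 1

Put $Z=X^1-X^2$ and $g=g_2-g_1$, and let
$$
D_t=b_1(t,X_t^1)-b_2(t,X_t^2),\qquad\theta_t=\sigma(t,X_t^1)-\sigma(t,X_t^2).
$$
By (F2), $Z,D,\theta\in\mathcal H$. They satisfy
$$
Z=-g+K*D+K\diamond\theta,\qquad|\theta|\le\rho(|Z|),\qquad D\le LZ\ \text{ on }\{Z\ge0\}. \tag{16}
$$
Let $\mu>0$. By (5),
$$
Z=-(g-P_\mu g)+K_\mu*(D+\mu Z)+K_\mu\diamond\theta .
$$
By Lemma 5(d), Proposition 10 applies with the kernel $K_\mu$. For $z=\mathbb EZ^+$ it gives
$$
z\le K_\mu*\mathbb E(D+\mu Z)^+\le K_\mu*\big((\mu+L)z+d_\mu\big),
$$
where $d_\mu=\mathbb E\big[(D-\mu|Z|)^+1_{\{Z<0\}}\big]$. Thus $(I-P_\mu)z\le K_\mu*(Lz+d_\mu)$. Applying the positive operator $I+\mu K*$ yields
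$$
z\le K*(Lz+d_\mu).
$$
By dominated convergence, $\|d_\mu\|_1\to0$ as $\mu\to\infty$. Now (F3) gives $z=0$. ∎

*Remark.* If $X^1,X^2$ are continuous on $[0,T]$, it suffices that $\sigma$ has a modulus satisfying (2) on each bounded interval. Indeed, let $\tau$ be the first time that $|X^1|\vee|X^2|\ge R$. Multiply $D$ and $\theta$ by $1_{(0,\tau]}$, and redefine $Z$ after $\tau$ by the equation in (16). Then (16) still holds, and the proof used nothing else. Finally let $R\to\infty$.

### Proof of Theorem 2

*Step 1: $b$ is Lipschitz in $x$, with constant $L>0$.* Put
$$
\sigma_k(t,x)=k\int_0^{1/k}\sigma(t,x+y)\,dy .
$$
This function is Lipschitz in $x$ with constant $k\rho(1/k)$, and $|\sigma_k-\sigma|\le\rho(1/k)$. Let $X^k$ be the solution with coefficient $\sigma_k$. By (F1) it is predictable for the augmented Brownian filtration. By (F2) the sequence $(X^k)$ is bounded in $\mathcal H$.

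For $Z=X^k-X^l$, formula (5) gives
$$
Z=K_L*(D+LZ)+K_L\diamond(\theta+r),
$$
where $D=b(\cdot,X^k)-b(\cdot,X^l)$, $\theta=\sigma(\cdot,X^k)-\sigma(\cdot,X^l)$ and $|r|\le\rho(1/k)+\rho(1/l)$. Since $|D|\le L|Z|$, we have $(D+LZ)^+\le2LZ^+$. Proposition 10 for $K_L$, together with (F3), gives
$$
\|\mathbb EZ^+\|_1\le C\big(\eta+C_\eta\|r\|^2\big),
$$
with $C$ independent of $k,l,\eta$. Interchanging $k$ and $l$, we see that $(X^k)$ is Cauchy in $L^1(dt\otimes\mathbb P)$. Its limit $X$ lies in $\mathcal H$ by Fatou's lemma.

The sequences $X^k$, $b(\cdot,X^k)$ and $\sigma_k(\cdot,X^k)$ are bounded in $\mathcal H$. They converge in measure to $X$, $b(\cdot,X)$ and $\sigma(\cdot,X)$, and hence also weakly in $\mathcal H$. The operators $K*$ and $K\diamond$ are weakly continuous, so $X$ solves (1). It is unique by Theorem 1.

*Step 2: $b$ is continuous in $x$.* As in [LS], put
$$
b^k(t,x)=\inf_{y\in\mathbb Q}\big(b(t,y)+k|x-y|\big),\qquad k>C_0 .
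$$
These functions are $k$-Lipschitz and obey the same growth bound as $b$. For each $t$ they increase to $b$, locally uniformly in $x$.

By Theorem 1, the corresponding solutions $X^k$ from Step 1 increase. They are bounded in $\mathcal H$. As in Step 1, their limit $\underline X$ solves (1) and is adapted to the augmented Brownian filtration.

Let $X'$ be any solution with data $(g',b',\sigma)$, where $g'-g\in\mathcal C_K$ and $b'\ge b$. The pair $(b^k,b')$ satisfies (3). So $X^k\le X'$ for all $k$, and $\underline X\le X'$. This proves both minimality and monotonicity. The largest solution is constructed symmetrically. If $b$ is one-sided Lipschitz, the two coincide by Theorem 1. ∎

### Proof of Corollary 3

(a) The quantity $\Lambda_K(4\rho(\varepsilon)/\varepsilon)$ is constant.

(b) We have $\|K_\lambda\|_2^2\le\|K\|_\infty/\lambda$, so $\Lambda_K(x)\le1+\|K\|_\infty x^2$. For $\varepsilon\le1$ we also have $\varepsilon\le\rho(\varepsilon)/\rho(1)$. The denominator in (2) is therefore at most a constant times $\rho(\varepsilon)^2$.

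(c) The function $\overline K(t)=Ct^{\alpha-1}\ell(t)^\kappa$ is nonincreasing. Since $K_\lambda\le\overline K$ and $\|K_\lambda\|_1\le1/\lambda$, for every $s>0$ we have
$$
\|K_\lambda\|_2^2\le\int_0^s\overline K(t)^2\,dt+\frac{\overline K(s)}\lambda .
$$
Take $s=(\lambda\log^\kappa\lambda)^{-1/\alpha}$. For large $\lambda$ this gives
$$
\|K_\lambda\|_2^2\lesssim\lambda^{-(2\alpha-1)/\alpha}(\log\lambda)^{\kappa/\alpha}.
$$
Hence $\Lambda_K(x)\lesssim x^{2\alpha/(2\alpha-1)}(\log x)^{\kappa/(2\alpha-1)}$ for large $x$. For small $\varepsilon$ it follows that
$$
\varepsilon^2\Lambda_K\big(4\rho(\varepsilon)/\varepsilon\big)\lesssim\varepsilon\,\ell(\varepsilon)^{(\kappa+2\alpha\beta)/(2\alpha-1)}\le\varepsilon\,\ell(\varepsilon).
$$
Since $\int_0^1d\varepsilon/(\varepsilon\ell(\varepsilon))=\infty$, condition (2) holds. ∎

## 6. Proof of Theorem 4

For the last assertion, (5) shows that $X^2-X^1=(I-P_\lambda)(g_2-g_1)$ when $\sigma=0$ and $b(x)=-\lambda x$.

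The implication (i)⇒(ii) follows from Theorem 1 and Corollary 3(a), after changing the signs of $K,b,\sigma$ if necessary. For (ii)⇒(iii), compare $Y$ with the zero solution.

Now assume (iii). For a bounded deterministic function $u$, put
$$
\mathcal E_t=\exp\Big(\int_0^tu\,dB-\frac12\int_0^tu^2\,ds\Big),\qquad x_u(t)=\mathbb E[\mathcal E_tY_t].
$$
Since $\mathcal E_t=1+\int_0^tu\mathcal E\,dB$, Itô's isometry gives
$$
x_u=1+K*(ux_u),\qquad x_u\ge0. \tag{17}
$$
This equation determines $x_u$ uniquely. The property that its solution is nonnegative for every bounded $u$ is unchanged when $K$ is replaced by $-K$. We use only this property from now on.

For a constant $M$, write $x_M$ for the solution with $u\equiv M$. We claim that
$$
\limsup_{M\to\infty}\ M\int_0^\delta(x_M+x_{-M})\,dt=\infty\qquad\text{for every }\delta\in(0,T]. \tag{18}
$$
Convolve the equation for $x_M$ with $x_{-M}$, convolve the equation for $x_{-M}$ with $x_M$, and add. This gives
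$$
2\,x_M*x_{-M}=1*(x_M+x_{-M}).
$$
Suppose that (18) fails for some $\delta$. Integrating the last identity over $[0,\delta]$, we get
$$
\frac\delta2\int_0^{\delta/2}x_M\le2\int_0^\delta x_M\int_0^\delta x_{-M}=O(M^{-2}).
$$
Then $1=x_M-MK*x_M$ tends to $0$ in $L^1(0,\delta/2)$, a contradiction. This proves (18).

By (18), after replacing $K$ by $-K$ if necessary, there are $\delta_k\to0$ and $M_k\to+\infty$ such that $M_k\int_0^{\delta_k}x_{M_k}\to\infty$. Fix $\lambda>0$. Let $u_k=M_k$ on $[0,\delta_k]$ and $u_k=-\lambda$ afterwards. Then $x_{u_k}=x_{M_k}$ on $[0,\delta_k]$, and (5) gives
$$
0\le x_{u_k}=x_{-\lambda}+K_\lambda*\phi_k,\qquad\phi_k=(M_k+\lambda)\,x_{M_k}1_{[0,\delta_k]}\ge0 .
$$
Here $\|\phi_k\|_1\to\infty$, and $\phi_k/\|\phi_k\|_1$ is an approximate identity. Dividing by $\|\phi_k\|_1$ and letting $k\to\infty$ gives $K_\lambda\ge0$.

Finally, $x_{-\lambda}(t)=1-\lambda\int_0^tK_\lambda\ge0$ gives $\lambda\|K_\lambda\|_1\le1$. This proves (i). ∎

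## References

[AE] E. Abi Jaber, O. El Euch, Multifactor approximation of rough volatility models, *SIAM J. Financial Math.* 10 (2019), 309–349.

[Al] A. Alfonsi, Nonnegativity preserving convolution kernels. Application to stochastic Volterra equations in closed convex domains and their approximation, *Stochastic Process. Appl.* 181 (2025), 104535.

[AS] A. Alfonsi, G. Szulda, On non-negative solutions of stochastic Volterra equations with jumps and non-Lipschitz coefficients, *Bernoulli* 31 (2025), 2890–2915.

[BK] Yu. A. Brudnyi, N. Ya. Krugljak, *Interpolation Functors and Interpolation Spaces I*, North-Holland, 1991.

[CF] O. Cañadas, M. Friesen, Comparison principles for stochastic Volterra equations, arXiv:2403.15801.

[CN] Ph. Clément, J. A. Nohel, Asymptotic behavior of solutions of nonlinear Volterra equations with completely positive kernels, *SIAM J. Math. Anal.* 12 (1981), 514–535.

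[GLS] G. Gripenberg, S.-O. Londen, O. Staffans, *Volterra Integral and Functional Equations*, Cambridge University Press, 1990.

[Ha] Y. Hamaguchi, Weak well-posedness of stochastic Volterra equations with completely monotone kernels and nondegenerate noise, *Ann. Appl. Probab.* 35 (2025), 1442–1488.

[H1] F. Huber, Pathwise non-uniqueness of the rough CIR and the rough Heston model, arXiv:2612.01310.

[H2] F. Huber, When does pathwise uniqueness fail for stochastic Volterra equations? A kernel criterion and the Mytnik–Salisbury threshold, arXiv:2612.11270.

[KS] A. Kulik, M. Scheutzow, Well-posedness, stability and sensitivities for stochastic delay equations: a generalized coupling approach, *Ann. Probab.* 48 (2020).

[LS] J.-P. Lepeltier, J. San Martín, Backward stochastic differential equations with continuous coefficient, *Statist. Probab. Lett.* 32 (1997), 425–430.

[LXY] P.-S. Li, J. Xiong, X. Yang, Pathwise uniqueness for the stochastic heat equation with a 3/4-Hölder diffusion coefficient, arXiv:2611.26544.

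[MS] L. Mytnik, T. S. Salisbury, Uniqueness for Volterra-type stochastic integral equations, arXiv:1502.05513.

[N] E. Neuman, Pathwise nonuniqueness in the rough Heston model, arXiv:2612.02277.

[PS1] D. J. Prömel, D. Scheffels, Stochastic Volterra equations with Hölder diffusion coefficients, arXiv:2204.02648.

[PS2] D. J. Prömel, D. Scheffels, Pathwise uniqueness for singular stochastic Volterra equations with Hölder coefficients, *Stoch. Partial Differ. Equ. Anal. Comput.* 13 (2025), 308–366.

[XZ] J. Xiong, J. Zheng, Pathwise nonuniqueness for fractional Volterra equations in the subcritical regime, arXiv:2612.05782.

[YW] T. Yamada, S. Watanabe, On the uniqueness of solutions of stochastic differential equations, *J. Math. Kyoto Univ.* 11 (1971), 155–167.
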